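\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.2cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\BTop}{\mathrm{BTop}}
\newcommand{\BO}{\mathrm{BO}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\BDiff}{\mathrm{BDiff}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\inte}{\operatorname{int}}

\theoremstyle{plain}
\newtheorem*{dualitytheorem}{Duality Theorem}
\newtheorem*{vanishingtheorem}{Vanishing Theorem}
\newtheorem*{realizationtheorem}{Realization Theorem}
\newtheorem*{disktheorem}{Disk Theorem}
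\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\title[Duality, vanishing, and realization theorems]{Duality, Vanishing, and Realization Theorems for Smooth Structures on Manifold Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A fiberwise homeomorphism of smooth manifold bundles has a rational invariant, its smooth structure class. Jain proved a duality theorem and a vanishing theorem for this class in the case of topologically trivial families of h-cobordisms. We prove both for arbitrary fiberwise homeomorphisms, and we prove a converse: in every odd fiber dimension $n\ge5$, over a base of any dimension, every class is realized up to a multiple. In particular, the K-theory classes of Farrell and Hsiang exist in $\pi_{4k}\BDiff_\partial(D^n)\otimes\Q$ for all $k\ge1$ and all odd $n\ge 5$. They were previously known for $4k$ up to about $3n/2$. The proof combines a circle action on $S^1\times S^{n-1}$ with a localization theorem for spaces of embeddings.
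\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Recall the calculation of Farrell and Hsiang \cite{FH78}. When $n$ is large compared with $i>0$,
\[
\pi_i\BDiff_\partial(D^n)\otimes\Q\cong
\begin{cases}
K_{i+1}(\Z)\otimes\Q& n\text{ odd},\\
0& n\text{ even}.
\end{cases}
\]
The group $K_{i+1}(\Z)\otimes\Q$ is $\Q$ if $4$ divides $i$, and is zero otherwise. Since the Alexander trick trivializes these disk bundles topologically, this is a statement about smooth structures on a fixed topological bundle.

The index theory of Dwyer, Weiss, and Williams \cite{DWW03} extends the underlying invariant from disks to all manifolds. Let $h:E'\to E$ be a homeomorphism over $B$ between smooth bundles with compact $n$-dimensional fibers. Write $\partial E$ for the vertical boundary and $\Q^w$ for the vertical orientation system. Then $h$ has a \emph{smooth structure class}
\[
\Theta(h)\in\pi_0\Gamma_B\cH^\%_B(E)\otimes\Q\cong\bigoplus_{k\ge1}H^{n+4k}(E,\partial E;\Q^w).
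\]
Suppose that $\partial E$ is the union of subbundles $\partial_0E$ and $\partial_1E$ along their common boundary, and that $h$ respects such decompositions. We then put $\Theta(h,\partial_i)=\Theta(h)-\Theta(h|\partial_i)$.

Jain \cite{Jai21} treated the case in which $E=M\times I$ and $E'$ is a family of h-cobordisms on $M$. Our first two theorems remove this hypothesis from his two main theorems.

\begin{dualitytheorem}[Theorem \ref{thm:duality}]
For every such homeomorphism $h$,
\[
\Theta(h,\partial_0)=(-1)^{n-1}\Theta(h,\partial_1).
\]
\end{dualitytheorem}

\begin{vanishingtheorem}[Theorem \ref{thm:vanishing}]
Let $n$ be even. If the fibers are closed, or more generally if $h$ is a diffeomorphism near the vertical boundary, then $\Theta(h)=0$.
\end{vanishingtheorem}

Our main result is that there is no other constraint in dimensions $n\ge 5$, however far the base lies outside the stable range.

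\begin{realizationtheorem}[Theorem \ref{thm:realization}]
Let $n\ge5$ be odd, and let $E\to B$ be any smooth bundle with compact $n$-dimensional fibers over any finite complex. Every class in $\bigoplus_{k\ge1}H^{n+4k}(E,\partial E;\Q^w)$ has a positive multiple of the form $\Theta(h)$, where $h:E'\to E$ is a homeomorphism of smooth bundles that is a diffeomorphism near the vertical boundary.
\end{realizationtheorem}

The case of a trivial disk bundle over a sphere is already new.

\begin{disktheorem}[Theorem \ref{thm:disk}]
For every odd $n\ge5$ and every $k\ge1$, the map
\[
\Theta:\pi_{4k}\BDiff_\partial(D^n)\otimes\Q\to K_{4k+1}(\Z)\otimes\Q\cong\Q
\]
is surjective, and the higher torsion of Igusa and Klein is nonzero on this homotopy group.
\end{disktheorem}

For $n\le3$ the inclusion $\OO(n)\to\Top(n)$ is an equivalence (for $n=3$ by \cite{Hat83}), and so $\Theta$ vanishes. Thus the span of the classes $\Theta(h)$, for $h$ smooth near the vertical boundary, is now determined in every fiber dimension. The table compares this with earlier work.

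\begin{center}
\small
\begin{tabular}{|l|p{6.2cm}|p{3.9cm}|}
\hline
Statement&Earlier scope&Scope here\\ \hline
Duality&topologically trivial h-cobordisms \cite{Jai21}&all homeomorphisms\\ \hline
Vanishing, $n$ even&the two ends of such a family \cite{Jai21}&all homeomorphisms\\ \hline
Realization, $n$ odd&$n\ge2\dim B+3$ \cite{GI14}&$n\ge5$, any $B$\\ \hline
Disks, $n$ odd&$4k$ up to about $3n/2$ \cite{KRW21}&$n\ge5$, any $k$\\ \hline
\end{tabular}
\end{center}

All of our results are rational. We give no bound on the multiple in the Realization Theorem.

\subsection{Proof Summary}

\begin{enumerate}\addtocounter{enumi}{-1}
\item The class $\Theta$ is a secondary form of the A-theory Euler class of a Euclidean bundle. Section \ref{sec:char} recalls this and proves a gluing formula.
\item The gluing formula carries the stable vanishing of Farrell and Hsiang down to every even dimension. Duality follows by doubling.
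\item Let $t$ generate $H^2(BS^1)$. We show that after inverting $t$, the equivariant homology of the space of framed circles in $\R^n$ is that of a point (Theorem \ref{thm:loc}). The same holds for embeddings of certain rational homology circles $N$ (Proposition \ref{prop:thick}).
\item We cut $S^1\times S^{n-1}$ into two homology circles $N$ and $N'$, both invariant under a circle action. Replacing an embedded copy of $N$ in $D^n$ by $N'$ gives a disk again. This produces a disk bundle over the Borel construction of the embedding space, whose torsion is a nonzero multiple of $t^{2k}$ (Lemma \ref{lem:torsion}).
\item By step (2), $t^{2k}$ is nonzero, and it remains detectable when $\R^n$ varies in a vector bundle (Lemma \ref{lem:families}). This gives exotic disks in all the tangent spaces of $E$ at once (Proposition \ref{prop:sigma}). Smoothing theory turns these into smooth structures on $E$.
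\end{enumerate}

\section{Related Work}

\subsection{Comparison to prior work of Goette, Igusa, Williams, and Jain}

The smooth structure class was introduced in \cite{GIW14}. Goette and Igusa \cite{GI14} conjectured that it vanishes for closed oriented even dimensional fibers. They also used a version of Hatcher's construction to realize classes when the fiber dimension is odd and at least $2\dim B+3$. Their homeomorphisms are required to be tangential. As Jain explains in \cite[\S2.1]{Jai21}, following Randal-Williams, this requirement makes the conjecture vacuous and affects other statements of \cite{GI14}. Jain reformulated the conjecture for the two ends of a topologically trivial family of h-cobordisms, and proved it using generalized Morse functions.

We drop the tangential requirement and put nothing in its place. Our proofs use neither the constructions of \cite{GI14} nor the duality and vanishing theorems of \cite{Jai21}.

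\subsection{Nearby literature and sources of ideas}

The range of the Farrell--Hsiang calculation for odd dimensional disks was extended to about $n$ by Krannich \cite{Kra22}. Krannich and Randal-Williams \cite{KRW21} then computed $\pi_i\BDiff_\partial(D^{2m+1})\otimes\Q$ for $i<3m-7$, and the rational homotopy type of $\mathrm{BSTop}(2m+1)$ in a corresponding range. Lobo Fernandes and Mu\~noz-Ech\'aniz \cite{LM26} have since treated solid tori, also in a range linear in the dimension. These papers compute entire homotopy groups in a range. We detect only the K-theory classes, but in all degrees.

The Vanishing Theorem is the answer predicted by the self-dual Euler characteristics of Weiss and Williams \cite{WW14}, and by the first layer of the orthogonal tower of $\BTop(n)$ described in \cite{KRW21}. We give a short direct proof. The main new content of this paper is the Realization Theorem.

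Several of its ingredients have antecedents. Bunke \cite{Bun00} showed that the higher analytic torsion of a group action is governed by its equivariant Euler characteristic. Actions built from isotropy groups of two coprime orders go back to Conner and Floyd \cite{CF59}. Theorem \ref{thm:loc} is modeled on Goodwillie's theorem on the periodic homology of free loop spaces \cite{Goo85}, and its convergence step follows Weiss \cite{Wei04}. The finiteness argument in Proposition \ref{prop:thick} is of the kind used by Kupers \cite{Kup19}.

\section{Characteristics associated with homeomorphisms of smooth bundles}\label{sec:char}

This section recalls the index theory that we need, defines the smooth structure class, and proves a gluing formula. Manifold bundles have compact fibers, and their bases are finite complexes. We thicken the base to a compact manifold when this is convenient.

\subsection{Euler sections}

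Let $\Wh$ be the cofiber of the unit $\mathbb S\to A(*)$. By the work of Waldhausen and Borel, $\Wh$ is rationally $\bigvee_{k\ge1}\Sigma^{4k+1}H\Q$, and we fix such an equivalence. The stable h-cobordism space of a point is $\cH(*)\simeq\Omega^{\infty+1}\Wh$. For a bundle $E\to B$ with $n$-dimensional fibers, put
\[
\sH^i(E)=\pi_{-i}\Gamma_B(E_+\wedge_BH\Q)\cong H^{n+i}(E,\partial E;\Q^w).
\]
The isomorphism is fiberwise Poincar\'e duality. These groups are covariant for all maps over $B$. We suppress the maps induced by inclusions.

We use the following results of \cite[\S\S3--5, 7--8]{DWW03}. Here $\gamma_n$ is the universal Euclidean bundle.
\begin{itemize}
\item[(D1)] There is an Euler section $e_n$ of $S^{\gamma_n}\wedge A(*)$ over $\BTop(n)$. It has a preferred nullhomotopy over $\BTop(n-1)$, where $\gamma_n=\gamma_{n-1}\oplus\R$.
\item[(D2)] Over the pair $(\BO(n),\BO(n-1))$, these data have a preferred lift from $A(*)$ to $\mathbb S$.
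\item[(D3)] The excisive Euler characteristic $\chi^\%(E)$ of a topological bundle is Poincar\'e dual to $e_n(T^vE)$, with the nullhomotopy (D1) along $\partial E$. If $E$ is smooth, the lift given by (D2) is the Becker--Gottlieb transfer.
\item[(D4)] The projection $E\times I\to E$ takes $\chi^\%(E\times I)$ to $\chi^\%(E)$.
\end{itemize}
Projecting to the $k$th summand of $\Wh$, we get from (D1) and (D2) classes
\[
w_{n,k}\in H^{n+4k+1}(\BTop(n);\Q^w),\qquad \hat w_{n,k}\in H^{n+4k+1}(\BTop(n),\BO(n);\Q^w),
\]
the second lifting the first. Let $\chi_k(E)\in\sH^{4k+1}(E)$ be the corresponding component of $\chi^\%(E)$. For closed fibers $\chi_k(E)=w_{n,k}(T^vE)$. By (D1), this is zero if $T^vE$ splits off a trivial line.

\subsection{The smooth structure class}

\begin{defn}
Let $h:E'\to E$ be a homeomorphism of smooth bundles over $B$. By (D2), each of the two smooth structures gives a nullhomotopy of the image of $\chi^\%(E)$ in $\Gamma_B(E_+\wedge_B\Wh)$. The two nullhomotopies form a loop, that is, a point of $\Gamma_B\cH^\%_B(E)$. Its rational class is $\Theta(h)$, with components $\Theta_k(h)\in\sH^{4k}(E)$.
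\end{defn}

Suppose that $h$ is a diffeomorphism near the vertical boundary. The derivative of $h$ gives a map $(E\times I,E\times\partial I)\to(\BTop(n),\BO(n))$. Then $\Theta_k(h)$ is the desuspension of the pullback of $\hat w_{n,k}$, taken with support away from $\partial E$.

Now let $W$ be a family of h-cobordisms with a topological trivialization $h:W\to M\times I$. Jain defines $\Theta(W,\partial_iW)$ by lifting the relative transfer along the nullhomotopy of the relative Euler characteristic supplied by $h$. This lift is the loop above for $W$, minus the loop for $\partial_iW$. Hence, with loops suitably oriented,
\[
\Theta(W,\partial_iW)=\Theta(h,\partial_i).
\]

\subsection{A gluing formula}

\begin{lemma}\label{lem:detect}
\begin{enumerate}
\item A class in $H^*(\BTop(n);\Q^w)$ is zero if it vanishes on $T^vM$ for every bundle $M$ of closed topological $n$-manifolds.
\item The map $H^*(\BTop(n),\BO(n);\Q^w)\to H^*(\BTop(n);\Q^w)$ is injective.
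\end{enumerate}
\end{lemma}

\begin{proof}
Rational cohomology is detected on finite complexes. A Euclidean bundle $\xi$ over a finite complex is the restriction of $T^v(S^\xi)$ to the zero section of its fiberwise one point compactification $S^\xi$. This proves (1).

The group $H^*(\BO(n);\Q^w)$ is zero for $n$ odd. For $n$ even it consists of the products of the Euler class with polynomials in the Pontryagin classes. All of these extend over $\BTop(n)$, by \cite{KS77}. So restriction to $\BO(n)$ is surjective, and (2) follows.
\end{proof}

\begin{prop}\label{prop:glue}
Let $K$ be a bundle of closed topological $n$-manifolds that is the union of subbundles $K_0$ and $K_1$ along their common boundary $J$. Then
\[
\chi_k(K)=\chi_k(K_0)+\chi_k(K_1)-\chi_k(J).
\]
If $h:K'\to K$ is a homeomorphism of smooth bundles that respects such decompositions, then
\[
\Theta(h)=\Theta(h|K_0')+\Theta(h|K_1')-\Theta(h|J').
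\]
\end{prop}

\begin{proof}
Over $\BTop(n-1)$ the section $e_n$ has two nullhomotopies: that of (D1), and the one obtained from it by reflecting the summand $\R$. They form a loop of sections, whose $k$th component is a class $z\in H^{n+4k}(\BTop(n-1);\Q^w)$. Both nullhomotopies are compatible with (D2), so $z$ comes with a lift $\hat z$ relative to $\BO(n-1)$.

Choose a fiberwise bicollar of $J$. Apply to $e_n(T^vK)$, at the two ends of the bicollar, the nullhomotopies given by the outward normals of $K_0$ and of $K_1$. This writes it as a sum of three sections with disjoint supports. The middle one is the loop just described, evaluated on $T^vJ$. Fixing the sign of $z$ once and for all, we get
\[
\chi_k(K)=\chi_k(K_0)+\chi_k(K_1)-z(T^vJ).
\]
By uniqueness of collars we may assume that $h$ respects bicollars. The same decomposition over $K\times I$ then gives the formula for $\Theta_k(h)$, with last term the secondary class of $h|J'$ defined by $\hat z$.

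It remains to identify $z$. Take $K=M\times S^1$, cut into two copies of $M\times I$, and project to $M$. The left side is zero because $T^vK$ splits off a line. By (D4) we obtain $0=2\chi_k(M)-2z(T^vM)$. Lemma \ref{lem:detect} now gives first $z=w_{n-1,k}$ and then $\hat z=\hat w_{n-1,k}$.
\end{proof}

\section{Review of smoothing theory, higher torsion, and embedding calculus}

This section states the remaining results that we quote. Throughout it, $n\ge5$.

\subsection{Smoothing theory}\label{subsec:smoothing}

For a rank $n$ vector bundle $V$, let $\Top(V)$ be the bundle of homeomorphism groups of its fibers. Put $\cT=\Top(V)/\OO(V)$. Let $\cL=\Omega^V\cT$ be the bundle whose fiber at $x$ is the space of pointed maps $S^{V_x}\to\cT_x$. We use the following facts from \cite[Essay V]{KS77} and \cite{BL74}.
\begin{itemize}
\item[(S1)] Let $E$ be a smooth bundle and $V=T^vE$. Taking tangent bundles gives an equivalence from the space of fiberwise smooth structures on $E$ that are standard near $\partial E$ to the space of sections of $\cT$ that are standard near $\partial E$.
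\item[(S2)] Consequently $\cL_x$ classifies smooth disk bundles whose boundary is identified with the sphere $S(V_x)$, naturally in $V_x$. Its base component is $\BDiff_\partial(D^n)$, and loop sum corresponds to boundary connected sum.
\item[(S3)] The space $\Top(n)/\OO(n)$ is simply connected, and its homotopy groups are finite in degrees at most $n$.
\end{itemize}

\subsection{Higher torsion}

Consider smooth bundles $E\to B$ with oriented fibers, on whose rational homology $\pi_1B$ acts trivially. The Igusa--Klein torsion $\tau(E)=\tau_{2k}(E)\in H^{4k}(B;\R)$ is a characteristic class of such bundles. It has the following properties \cite{Igu08}.
\begin{itemize}
\item[(T1)] If $E_1$ and $E_2$ are glued along a codimension zero subbundle of their vertical boundaries, then $\tau(E_1\cup E_2)=\tau(E_1)+\tau(E_2)-\tau(E_1\cap E_2)$.
\item[(T2)] If $D\to E$ is an oriented linear disk or sphere bundle with fiber $X$, then $\tau(D)-\chi(X)\tau(E)$ is the transfer of a class in $H^{4k}(E;\R)$. That class is zero if $D\to E$ is trivial.
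\item[(T3)] The circle bundle of a complex line bundle $L$ has torsion $\gamma\, c_1(L)^{2k}$, where $\gamma=\pm\zeta(2k+1)/(2k)!\ne0$.
\end{itemize}

\begin{lemma}\label{lem:compare}
Let $\alpha\in\pi_{4k}\BDiff_\partial(D^n)$, and let $h$ be the Alexander trivialization of the associated bundle. If $\tau(\alpha)\neq0$, then $\Theta_k(h)\ne0$.
\end{lemma}

\begin{proof}
Regard $\alpha$ as a topologically trivial family of h-cobordisms on $D^{n-1}$. By \cite[Corollary 12.3]{DWW03}, in the form recalled in \cite[\S3.3]{Jai21}, the integral version of $\Theta$ is an equivalence from the stable space of such families to $\cH(*)$. If $\Theta_k(h)=0$, then a multiple of $\alpha$ becomes trivial after multiplying the fibers by a cube. By (T1) and (T2), this forces $\tau(\alpha)=0$.
\end{proof}

\subsection{Embedding calculus}

The first two facts below are from \cite{Wei99,GW99,GK15}. The third is \cite[Theorem 2.6]{Goo92}.
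\begin{itemize}
\item[(E1)] Attach $r\ge2$ disjoint handles of index $q\le1$ to a $1$-manifold. The resulting $r$-cube of spaces of embeddings into $\R^n$ is $(3-n+r(n-2-q))$-cartesian.
\item[(E2)] Let $A$ be a compact $n$-manifold built on a closed part $\partial_0A$ of its boundary from handles of index at most $n-3$. Let $Z$ be an $n$-manifold, and fix an embedding $A\to Z$ that takes $\partial_0A$ to $\partial Z$. The space of embeddings relative to $\partial_0A$ maps to a tower $T_j$, with connectivity tending to infinity. The space $T_1$ consists of bundle maps $TA\to TZ$ relative to $\partial_0A$. For $j\ge2$, the fiber of $T_j\to T_{j-1}$ is the space of compactly supported sections of a fibration over the space of $j$-element subsets $S\subset A\setminus\partial_0A$. The fiber of this fibration at $S$ is the total homotopy fiber of the cube $S'\mapsto\Emb(S',Z)$, $S'\subset S$. It is $(j-1)(n-2)$-connected.
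\item[(E3)] Suppose that for all $r\geq1$, every $r$-dimensional face of a $(j+1)$-cube of spaces is $cr$-cartesian. Then the cube is $(j+c(j+1))$-cocartesian.
\end{itemize}

\section{Localization theorems for spaces of embeddings}

This section proves that certain embedding spaces look like a point once $t$ is inverted. Subsection \ref{subsec:circles} treats framed circles, Subsection \ref{subsec:thick} treats thickenings of a circle, and Subsection \ref{subsec:families} passes to families. We assume $n\ge5$. Chains have rational coefficients, and all limits and colimits are homotopy limits and colimits. For a space $Y$, let $\tilde C_*(Y)$ be the fiber of the augmentation $C_*(Y)\to\Q$.

\begin{defn}
A connected $S^1$-space $Y$ is \emph{periodically trivial} if for every $m$ there is an $r$ such that the cap product
\[
t^r:H_{m+2r}\big(\tilde C_*(Y)_{hS^1}\big)\to H_m\big(\tilde C_*(Y)_{hS^1}\big)
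\]
is zero.
\end{defn}

\subsection{Framed circles}\label{subsec:circles}

For an oriented $1$-manifold $U$, let $\cP(U)$ be the space of pairs $(e,g)$. Here $e:U\to\R^n$ is an embedding, and $g:U\to\Spin(n)$ is a map such that $g(u)$ takes the first basis vector to the unit tangent vector of $e$ at $u$. This is a continuous contravariant functor for orientation preserving embeddings. In particular, $S^1$ acts on $\cP(S^1)$.

If $U$ is a union of $r$ open intervals, then $\cP(U)\simeq\Conf_r(\R^n)\times\Spin(n)^r$, which is $2$-connected. The space $\Emb(S^1,\R^n)$ is simply connected by general position. The space $\cP(S^1)$ fibers over it with fiber the free loop space of $\Spin(n-1)$, so $\cP(S^1)$ is simply connected too.

\begin{theorem}\label{thm:loc}
The $S^1$-space $\cP(S^1)$ is periodically trivial.
\end{theorem}

\begin{proof}
Put $G=\tilde C_*(\cP(-))$ and fix $j\ge1$. Let $\cD_j(U)$ be the $\infty$-category of orientation preserving embeddings $D\to U$, where $D$ is a union of at most $j$ open intervals. Define
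\[
T_jG(U)=\lim_{D\in\cD_j(U)^{\mathrm{op}}}G(D).
\]
This is the context-free Taylor approximation of \cite{BW13,Tur13}. The map $G(U)\to T_jG(U)$ is natural for embeddings, so it is $S^1$-equivariant when $U=S^1$. It is an equivalence when $U$ is a union of at most $j$ intervals.

Let $A_0,\dots,A_j\subset U$ be disjoint closed subsets, and write $A_S=\bigcup_{i\in S}A_i$. Then $T_jG$ takes the cube $S\mapsto U\setminus A_S$ to a cartesian cube \cite{BW13}. The reason is that any $j$ points of $U$ miss one of the $A_i$.

\medskip\noindent\emph{Step 1: the map $G(S^1)\to T_jG(S^1)$ is $(j+1)$-connected.} We use two cubes $S\mapsto\cP(U\setminus A_S)$. In the first, $U$ is a union of $j+1$ intervals, the $A_i$ are its components, and we put $q=0$. In the second, $U=S^1$, the $A_i$ are arcs, and we put $q=1$.

We claim that every $r$-dimensional face is $(2-q)r$-cartesian. For $r=1$, a face is a map of $2$-connected spaces if $q=0$, and a map of simply connected spaces if $q=1$. For $r\ge2$, note that $\cP(U)$ is the homotopy pullback of
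\[
\Emb(U,\R^n)\to\mathrm{Map}(U,S^{n-1})\leftarrow\mathrm{Map}(U,\Spin(n)).
\]
The two mapping spaces give cartesian cubes. So (E1) applies, and $3-n+r(n-2-q)\ge(2-q)r$ because $r(n-4)\ge n-3$. This proves the claim.

By (E3), the cube of spaces is $(j+(2-q)(j+1))$-cocartesian. Hence the cube of values of $G$ is $(2-q)(j+1)$-cartesian.

The first cube now shows that $G(U)\to T_jG(U)$ is $(2j+2)$-connected when $U$ is a union of $j+1$ intervals. For the second cube, consider
\[
G(S^1)\to\lim_{S\ne\emptyset}G(S^1\setminus A_S)\to\lim_{S\ne\emptyset}T_jG(S^1\setminus A_S)\simeq T_jG(S^1).
\]
The first map is $(j+1)$-connected. The second is induced by equivalences at all vertices but the last, where it is $(2j+2)$-connected. It is therefore $(j+2)$-connected.

\medskip\noindent\emph{Step 2: $t^j$ acts as zero on $T_jG(S^1)$.} Let $\cD^+\subset\cD_j(S^1)$ be the full subcategory on the nonempty $D$. We have $G(\emptyset)=0$, and no nonempty $D$ maps to $\emptyset$. So $T_jG(S^1)$ is the limit of $G$ over $(\cD^+)^{\mathrm{op}}$. It is therefore a module, $S^1$-equivariantly, over the limit of the constant functor $\Q$, which is the cochain algebra $C^*(|\cD^+|)$. It suffices to show that $t^j=0$ in $H^*(|\cD^+|_{hS^1};\Q)$.

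Let $R(U)$ be the space of probability measures on $U$ supported on at most $j$ points. This is a continuous covariant functor of $U$. For $D\in\cD^+$, shrinking each interval to its midpoint deforms $R(D)$ onto a simplex, so $R(D)$ is contractible. We obtain equivariant maps
\[
|\cD^+|\xleftarrow{\ \simeq\ }\operatorname*{colim}_{D\in\cD^+}R(D)\longrightarrow R(S^1)\longrightarrow\C^j\setminus0 .
\]
The last map is $\mu\mapsto(\int z\,d\mu,\dots,\int z^j\,d\mu)$. It avoids the origin by the Vandermonde determinant. The circle acts on $\C^j$ with weights $1,\dots,j$, so the Euler class $j!\,t^j$ vanishes on $(\C^j\setminus0)_{hS^1}$. This proves Step 2.

\medskip
Given $m$, choose $j\ge m$. By Step 1, $H_m(G(S^1)_{hS^1})$ injects into $H_m(T_jG(S^1)_{hS^1})$. By Step 2, the map $t^j$ into the former group is zero.
\end{proof}

\subsection{Thickenings of a circle}\label{subsec:thick}

Let $N_0=S^1\times D^{n-1}$, with the circle rotating the first factor. Let $P_0\subset\Emb(N_0,\R^n)$ consist of the orientation preserving embeddings whose derivative along the core is a nullhomotopic loop in $\mathrm{GL}_n(\R)$. Restriction to the framed core identifies $P_0$ with $\cP(S^1)/\{\pm1\}$, up to equivariant weak equivalence. So $P_0$ is connected and its universal cover is $\cP(S^1)$. By transfer, $\tilde C_*(P_0)$ is an equivariant retract of $\tilde C_*(\cP(S^1))$. Thus both connected covers of $P_0$ are periodically trivial.

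\begin{prop}\label{prop:thick}
Let $N$ be a compact connected $n$-manifold with a circle action, containing $N_0$ equivariantly in its interior. Suppose that $N$ is built on $N_0$ from handles of index at most $2$, and that $H_*(N,N_0;\Q)=0$. Then every component $Y$ of $\Emb(N,\R^n)$ lying over $P_0$ is periodically trivial.
\end{prop}

\begin{proof}
The restriction $Y\to P_0$ is a fibration by isotopy extension. We will show that each component of its fiber has finite homotopy groups, and hence is rationally acyclic. Granting this, let $P'$ be the cover of $P_0$ corresponding to the image of $\pi_1Y$. The lift $Y\to P'$ is a rational homology equivalence. It is equivariant because the circle is connected. The proposition follows.

Fix $e\in Y$. Put $A=N\setminus\inte N_0$ and $Z=\R^n\setminus\inte e(N_0)$. The fiber through $e$ is a union of components of the space of embeddings $A\to Z$ relative to $\partial N_0$. Since $2\le n-3$, we may apply (E2). It suffices to show that $T_1$ and all higher layers have finite homotopy groups in positive degrees. Note that $Z$ is simply connected and homotopy finite.

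The embedding $e$ trivializes $TA$, so $T_1$ is the space of maps $A\to Z\times\mathrm{GL}_n(\R)$ relative to $\partial N_0$. The components of the target are simple spaces with finitely generated homotopy groups. The homotopy groups of $T_1$ are thus built from finitely many subquotients of groups $H^*(A,\partial N_0;\pi)$ with $\pi$ finitely generated. These groups are finite.

Put $A^\circ=A\setminus\partial N_0$, so that $H_c^*(A^\circ;\Q)=0$. The product $(A^\circ)^j$ is stratified by $\Conf_j(A^\circ)$ and copies of $\Conf_i(A^\circ)$ with $0<i<j$. The K\"unneth formula and induction on $j$ give $H^*_c(\Conf_j(A^\circ);\Q)=0$ for all $j\ge1$.

The homotopy groups of the $j$th layer are built from finitely many subquotients of groups $H^*_c(\Conf_j(A^\circ)/\Sigma_j;\pi)$. Here $\pi$ is a local system of homotopy groups of the total fibers in (E2). These are finitely generated, because the total fibers are simply connected and are formed from simply connected spaces of finite type. On $\Conf_j(A^\circ)$ the system $\pi$ is pulled back from $\Conf_j(Z)$, which is simply connected, so it is constant there. By transfer, the cohomology groups in question are rationally zero. They are also finitely generated, and hence finite.
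\end{proof}

\subsection{Families}\label{subsec:families}

\begin{lemma}\label{lem:families}
Let $\mathcal Y\to X$ be a fiber bundle over a finite complex, with a fiberwise circle action. Suppose that each fiber $\mathcal Y_x$ has a finite positive number of components, all periodically trivial. Then for each $i\geq 0$ there is a class
\[
\beta\in\pi_{2i}\Gamma\big(X;\,x\mapsto C_*(\mathcal Y_x)_{hS^1}\big)
\]
such that $\langle t^i,\beta_x\rangle\neq0$ for all $x$.
\end{lemma}

\begin{proof}
Consider the fiber sequence of parametrized spectra
\[
K_x\to C_*(\mathcal Y_x)_{hS^1}\to C_*(\pi_0\mathcal Y_x\times BS^1),
\]
on which $t$ acts. The third term has a global section $\beta_i$ of degree $2i$: the sum over all components of the class dual to $t^i$. These satisfy $t\beta_{i+1}=\beta_i$. The obstruction to lifting $\beta_i$ lies in $\pi_{2i-1}\Gamma(X;K)$, and it is therefore divisible by every power of $t$.

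Filter $\pi_m\Gamma(X;K)$ by the skeleta of $X$. The $p$th quotient is a subquotient of $H^p(X;\pi_{m+p}K)$, for $0\le p\le\dim X$. By periodic triviality, for each $m$ there is an $r$ such that $t^r:\pi_{m+2r}\Gamma\to\pi_m\Gamma$ is zero on all of these quotients, and so raises filtration. A composite of $\dim X+1$ such maps is zero. Hence the obstruction vanishes, and we take $\beta$ to be a lift of $\beta_i$.
\end{proof}

\section{Disk bundles from a circle action}

This section constructs disk bundles and computes their torsion. It ends with Proposition \ref{prop:sigma}, which is the input to the Realization Theorem. Throughout, $n\ge5$ is odd.

\subsection{Two homology circles with the same boundary}

Let $\Sigma=S^1\times S^{n-1}$, where $S^{n-1}\subset\C^2\times\R^{n-4}$. Let the circle act by
\[
\lambda\cdot(s,a,b,v)=(\lambda^{15}s,\lambda^5a,\lambda^3b,v).
\]
The arc $c(\theta)=(1,\cos\theta,\sin\theta,0)$, for $0\le\theta\le\pi/2$, meets each orbit at most once. Its endpoints have stabilizers of orders $5$ and $3$, and its other points have trivial stabilizer.

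Take thin invariant tubes around the orbits of $c(0)$, $c(\pi/4)$, and $c(\pi/2)$. Join them by invariant neighborhoods $S^1\times D^1\times D^{n-2}$ of the two annuli swept out by the rest of the arc. We call these two pieces round handles. Let $N$ be the union, with corners rounded, and let $N'=\Sigma\setminus\inte N$. Let $N_0\subset\inte N$ be a smaller tube around the middle orbit.

\begin{lemma}\label{lem:N}
The pair $(N,N_0)$ satisfies the hypotheses of Proposition \ref{prop:thick}, and some embedding $N\to\R^n$ restricts to a point of $P_0$. The coordinate $s$ gives integral homology equivalences $N\to S^1$ and $N'\to S^1$. The map $\pi_1\partial N\to\pi_1N'$ is surjective.
\end{lemma}

\begin{proof}
Each outer tube consists of a $0$-handle and a $1$-handle. Each round handle consists of a $1$-handle and a $2$-handle. So $N$ is built on $N_0$ from handles of index at most $2$.

The manifold $N$ is a regular neighborhood of the $2$-complex swept out by the arc. This is the double mapping cylinder of maps $S^1\leftarrow S^1\to S^1$ of degrees $5$ and $3$. Hence $H_2N=0$, and $H_1N$ is generated by $x$ and $y$ with the relation $5x=3y$. The map $s$ sends $x$ to $3$ and $y$ to $5$, so it is a homology equivalence. It has degree $15$ on the core of $N_0$, and therefore $H_*(N,N_0;\Q)=0$.

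Since $N$ lies near the locus $v=0$, it is contained in $S^1\times(S^{n-1}\setminus\text{point})\cong S^1\times\R^{n-1}$. This embeds in $\R^n$, and after a reflection we may assume that the embedding preserves orientation on $N_0$. Twisting $S^1\times\R^{n-1}$ by the generator of $\pi_1\mathrm{SO}(n-1)$ changes the derivative along the core of $N_0$ by $15$ times the generator of $\pi_1\mathrm{SO}(n)=\Z/2$. So either the twisted or the untwisted embedding restricts to a point of $P_0$.

By duality, $H_i(\Sigma,N')\cong H^{n-i}(N)$. Thus $H_i(\Sigma)\to H_i(\Sigma,N')$ is an isomorphism for $i=n-1,n$, and the relative groups vanish otherwise. It follows that $s:N'\to S^1$ is a homology equivalence.

The spine of $N$ has codimension at least $3$. So $\pi_1N'\cong\pi_1\Sigma=\Z$ and $\pi_1\partial N\cong\pi_1N$. The latter group surjects onto $\pi_1\Sigma$.
\end{proof}

Identify $\R^n$ with $\inte D^n$, equivariantly for $\OO(n)$. For $e\in\Emb(N,\R^n)$, put
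\[
Z_e=D^n\setminus\inte e(N),\qquad D_e=Z_e\cup_{\partial N}N'.
\]

\begin{lemma}\label{lem:disk}
The manifold $D_e$ is diffeomorphic to $D^n$.
\end{lemma}

\begin{proof}
By general position $Z_e$ is simply connected. By Lemma \ref{lem:N} and van Kampen's theorem, so is $D_e$. The map $s$ gives homology equivalences from both $D^n=Z_e\cup N$ and $D_e=Z_e\cup N'$ to the homotopy pushout of $Z_e\leftarrow\partial N\to S^1$. So $D_e$ is contractible, and its boundary is the standard sphere. Such a manifold is a disk for $n\ge6$, and also for $n=5$ \cite[\S9]{Mil65}.
\end{proof}

The circle acts on $N$ and on $N'$, and the actions agree on the common boundary. The manifolds $D_e$ therefore form a smooth bundle over $\Emb(N,\R^n)_{hS^1}$, with vertical boundary identified with $S^{n-1}$. Explicitly, a map from a compact manifold $B$ to this Borel construction is a principal circle bundle $Q\to B$ together with a fiberwise embedding of $Q\times_{S^1}N$ in $B\times\inte D^n$. We replace its image by $Q\times_{S^1}N'$. This construction is natural for isometries of $\R^n$.

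\subsection{The torsion calculation}

\begin{lemma}\label{lem:torsion}
The bundle of disks $D_e$ has torsion $2(3^{2k}-1)(5^{2k}-1)\,\gamma\,t^{2k}$.
\end{lemma}

\begin{proof}
For a compact oriented $S^1$-manifold $X$, write the torsion of the associated bundle over a large complex projective space as $[X]\,\gamma\,t^{2k}$. By (T3), an orbit with stabilizer of order $m$ has $[X]=m^{2k}$. The total space of its associated bundle is a lens space, which has no real cohomology in degree $4k$. So by (T2), an oriented equivariant disk or sphere bundle over this orbit, with fiber $F$, has $[X]=\chi(F)m^{2k}$.

The manifold $\Sigma$ is an $S^{n-1}$-bundle over an orbit with $m=15$. Thus $[\Sigma]=2\cdot15^{2k}$.

The three tubes in $N$ contribute $5^{2k}+1+3^{2k}$. Each round handle is attached along $S^1\times S^0\times D^{n-2}$, so by (T1) it contributes $1-2$. Thus $[N]=3^{2k}+5^{2k}-1$.

The boundaries of the tubes have odd dimensional sphere fibers, and contribute $0$ to $[\partial N]$. Each round handle replaces $S^1\times S^0\times D^{n-2}$ in the boundary by $S^1\times D^1\times S^{n-3}$, and both of these have value $2$. Thus $[\partial N]=0$. Applying (T1) to $\Sigma=N\cup N'$ gives
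\[
[N']-[N]=[\Sigma]-2[N]=2(3^{2k}-1)(5^{2k}-1).
\]

By Alexander duality, the monodromy acts trivially on the homology of $Z_e$. So (T1) applies to the bundles with fibers $Z_e\cup N'$ and $Z_e\cup N$. The second is trivial, and hence the first has torsion $([N']-[N])\gamma t^{2k}$.
\end{proof}

\subsection{Exotic disks in a vector bundle}

\begin{prop}\label{prop:sigma}
Let $V$ be a vector bundle of odd rank $n\ge5$ over a finite complex $X$, and let $\cL=\Omega^V\cT$ be as in Subsection \ref{subsec:smoothing}. For every $k\ge1$ there is a class $\sigma\in\pi_{4k}\Gamma(X;\cL)$ such that each $\sigma_x\in\pi_{4k}\BDiff_\partial(D^n)$ has nonzero torsion.
\end{prop}

\begin{proof}
By Lemma \ref{lem:N}, some component of $\Emb(N,\R^n)$ lies over $P_0$. Its union with its mirror image is an $\OO(n)\times S^1$-space with two components. Both are periodically trivial, by Proposition \ref{prop:thick}. Let $\mathcal Y\to X$ be the bundle with this fiber associated to $V$. By Lemma \ref{lem:disk} and (S2), the disks $D_e$ are classified by a fiberwise map $f:\mathcal Y_{hS^1}\to\cL$. Lemma \ref{lem:families} gives a section $\beta$ of degree $4k$ of the fiberwise chains on $\mathcal Y_{hS^1}$. By Lemma \ref{lem:torsion}, $\langle f^*\tau,\beta_x\rangle\neq0$ for all $x$.

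It remains to pass from homology to homotopy. We first show that $\cL_\Q=\Omega^V\cT_\Q$ is fiberwise an infinite loop space, where the subscript denotes fiberwise rationalization. Since $n$ is odd, $S^n_\Q=K(\Q,n)$, whose space of pointed self-equivalences is homotopy discrete. So the bundle $S^V_\Q$ depends only on the orientation character, and it is equivalent to $S_\Q^{\det V\oplus\R^{n-1}}$. Hence
\[
\cL_\Q\simeq\Omega^3\mathcal Z,\qquad\text{where }\ \mathcal Z=\Omega^{n-4}\Omega^{\det V}\cT_\Q .
\]
The fibers of $\mathcal Z$ are simply connected by (S3).

Quillen's equivalence $\lambda$ \cite{Qui69}, from simply connected rational spaces to connected differential graded Lie algebras, takes $S^2_\Q$ to the free Lie algebra on one generator of degree $1$. So $\Omega^2\mathcal Z_x$ is naturally the infinite loop space of the desuspension of the chain complex underlying $\lambda\mathcal Z_x$. Looping once more, we obtain a parametrized rational spectrum $\mathfrak l$ and an equivalence $\cL_\Q\simeq\Omega^\infty\mathfrak l$ of bundles of loop spaces.

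The map $f$ is now adjoint to a map of parametrized spectra $C_*(\mathcal Y_x)_{hS^1}\to\mathfrak l_x$. The image of $\beta$ is a class
\[
\sigma'\in\pi_{4k}\Gamma(X;\mathfrak l)\cong\pi_{4k}\Gamma(X;\cL)\otimes\Q,
\]
where the isomorphism follows by induction over the cells of $X$.

By (T1) and (S2), $\tau$ is a primitive class on $\cL_x$. It therefore descends to a primitive class on the connected space $\Omega^\infty\mathfrak l_x$. The rational homology of this space is the free graded commutative algebra on $\pi_*\mathfrak l_x$. A primitive class vanishes on decomposables, so it factors through the counit $H_{4k}(\Omega^\infty\mathfrak l_x;\Q)\to\pi_{4k}\mathfrak l_x$. Consequently $\tau(\sigma'_x)=\langle f^*\tau,\beta_x\rangle\ne0$. A multiple of $\sigma'$ gives the required class.
\end{proof}

\section{Calculations of the smooth structure class}

We now prove the theorems of the introduction. Subsection \ref{subsec:van} treats vanishing and duality, with no restriction on $n$. Subsection \ref{subsec:real} treats realization.

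\subsection{Proofs of the vanishing and duality theorems}\label{subsec:van}

\begin{prop}\label{prop:w}
If $n$ is even, then $\hat w_{n,k}=0$ for all $k\ge1$.
\end{prop}

\begin{proof}
Fix $k$. By (S2), (S3), and the Farrell--Hsiang calculation, there is an even $d>n$ such that $\Top(d)/\OO(d)$ is rationally $(d+4k+2)$-connected. Then
\[
H^{d+4k+1}(\BTop(d);\Q^w)\cong H^{d+4k+1}(\BO(d);\Q^w)=0,
\]
because the degree is odd. So $w_{d,k}=0$.

Let $E$ be a topological bundle with $d$-dimensional fibers, over a base of any dimension. Its fiberwise double has $\chi_k=0$. Apply Proposition \ref{prop:glue} to the double and push forward along the fold map. This gives $2\chi_k(E)=\chi_k(\partial E)$.

Now take $E=M\times D^{d-n}$, where $M$ is any bundle of closed topological $n$-manifolds. The sphere $S^{d-n-1}$ has odd dimension, so $T^v\partial E$ splits off a line and $\chi_k(\partial E)=0$. Hence $\chi_k(E)=0$, and $\chi_k(M)=0$ by (D4). Lemma \ref{lem:detect} gives first $w_{n,k}=0$ and then $\hat w_{n,k}=0$.
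\end{proof}

\begin{theorem}\label{thm:vanishing}
Let $h:E'\to E$ be a homeomorphism of smooth bundles with fibers of even dimension $n$. Then
\[
2\Theta(h)=\Theta(h|\partial E').
\]
In particular, $\Theta(h)=0$ if the fibers are closed or if $h$ is a diffeomorphism near the vertical boundary.
\end{theorem}

\begin{proof}
For closed fibers, $\Theta_k(h)$ is pulled back from $\hat w_{n,k}=0$. In general, apply the closed case and Proposition \ref{prop:glue} to the double of $h$, and push forward along the fold map.
\end{proof}

\begin{theorem}\label{thm:duality}
Let $h:E'\to E$ be a homeomorphism of smooth bundles with $n$-dimensional fibers. Suppose that it respects decompositions of the vertical boundaries into subbundles $\partial_0$ and $\partial_1$ meeting along their common boundary. Then
\[
\Theta(h,\partial_0)=(-1)^{n-1}\Theta(h,\partial_1).
\]
\end{theorem}

\begin{proof}
Let $h_0$, $h_1$, and $h_{01}$ be the restrictions of $h$ to $\partial_0$, $\partial_1$, and their intersection.

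If $n$ is odd, Theorem \ref{thm:vanishing} gives $2\Theta(h_0)=\Theta(h_{01})=2\Theta(h_1)$ in $\sH^*(E)$. Hence $\Theta(h,\partial_0)=\Theta(h,\partial_1)$.

If $n$ is even, Theorem \ref{thm:vanishing} and Proposition \ref{prop:glue} give
\[
2\Theta(h)=\Theta(h|\partial E')=\Theta(h_0)+\Theta(h_1)-\Theta(h_{01}).
\]
The last term is zero, since the intersection has closed fibers of even dimension. Hence $\Theta(h,\partial_0)+\Theta(h,\partial_1)=0$.
\end{proof}

Applied to a topological trivialization $W\to M\times I$, Theorem \ref{thm:duality} recovers the duality theorem of \cite{Jai21}, and with it the vanishing theorem of that paper.

\subsection{Proofs of the disk and realization theorems}\label{subsec:real}

\begin{theorem}\label{thm:disk}
For $n\ge5$ odd and $k\ge1$, both $\tau_{2k}$ and $\Theta_k$ are nonzero on $\pi_{4k}\BDiff_\partial(D^n)$.
\end{theorem}

\begin{proof}
Apply Proposition \ref{prop:sigma} with $X$ a point, and then Lemma \ref{lem:compare}.
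\end{proof}

\begin{theorem}\label{thm:realization}
Let $E\to B$ be a smooth bundle with fibers of odd dimension $n\ge5$, and let $y\in\bigoplus_{k\ge1}\sH^{4k}(E)$. Then there are an integer $m>0$ and a homeomorphism of smooth bundles $h:E'\to E$, which is a diffeomorphism near the vertical boundary, such that $\Theta(h)=my$.
\end{theorem}

\begin{proof}
Put $V=T^vE$. Let $\mathcal G$ be the group of sections of $\Top(V)$ that are the identity near $\partial E$. By (S1), the image of $g\in\mathcal G$ in $\cT$ determines a homeomorphism of smooth bundles $h_g:E_g\to E$. We will show that the classes $\Theta(h_g)$ form a subgroup that spans.

The bundle $\Top(V)$ is the fiberwise loop space of $E\times\BTop(n)$, based at the classifying map of $V$. Looping $\hat w_{n,l}$ gives a class $u_l\in H^{n+4l}(\Top(V),E;\Q^w)$, relative to the identity section. The map $E\times I\to\BTop(n)$ that defines $\Theta(h_g)$ is the loop $g$, so
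\[
\Theta_l(h_g)=g^*u_l .
\]
Products in $\mathcal G$ correspond to concatenation of loops. Hence $g\mapsto\Theta(h_g)$ is a homomorphism.

Fix $k$, and take $\sigma$ from Proposition \ref{prop:sigma} with $X=E$. We claim that a multiple of $\sigma$ lifts from $\cT$ to $\Top(V)$. For $n$ odd, the Pontryagin classes give a map $\BO(n)\to\prod_{1\le i\le(n-1)/2}K(\Q,4i)$ that is a rational isomorphism on higher homotopy groups. This map factors through $\BTop(n)$. Therefore
\[
\pi_{4k-1}\Gamma(E;\Omega^V\OO(V))\to\pi_{4k-1}\Gamma(E;\Omega^V\Top(V))
\]
is rationally injective, and the claim follows from the long exact sequence. The lift is adjoint to a fiberwise pointed map
\[
\rho:S^{V\oplus\R^{4k}}\to\Top(V).
\]
Let $U$ be the Thom class of $V\oplus\R^{4k}$, and write $\rho^*u_l=U\cdot c_l$ with $c_l\in H^{4(l-k)}(E;\Q)$. Then $c_l=0$ for $l<k$. The value of $c_k$ at $x$ is the smooth structure class of the disk bundle given by our multiple of $\sigma_x$. By Lemma \ref{lem:compare}, $c_k$ is nowhere zero.

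Now let $y_k\in\sH^{4k}(E)=H^{n+4k}(E,\partial E;\Q^w)$. Form the fiberwise telescope of the self-maps of $S^{V\oplus\R^{4k}}$ of degrees $2,3,4,\dots$ in the last coordinate. Since $n+4k$ is odd, this is the bundle of Eilenberg--MacLane spaces $K(\Q^w,n+4k)$. So $y_k$ is represented by a section of the telescope that is trivial near $\partial E$. By compactness, this section factors through a finite stage. We obtain a section $s$ of $S^{V\oplus\R^{4k}}$, trivial near $\partial E$, with $s^*U=m_ky_k$ for some integer $m_k>0$. Then $g=\rho\circ s$ satisfies
\[
\Theta_l(h_g)=0\ \text{ for }l<k,\qquad\Theta_k(h_g)=m_kc_k\,y_k .
\]

The groups $\sH^{4k}(E)$ vanish for large $k$. Descending induction on $k$ now shows that the classes $\Theta(h_g)$ span $\bigoplus_{k\geq1}\sH^{4k}(E)$ over $\Q$. A subgroup that spans a rational vector space contains a positive multiple of every element.
\end{proof}

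We end by returning to h-cobordisms. The equivalence between topologically trivial families on $M$ and $\Gamma_B\cH^\%_B(M)$ requires stabilizing the fibers. For even dimensional fibers, rational surjectivity on components does not.

\begin{corollary}
Let $M\to B$ be a smooth bundle whose fibers have even dimension at least $4$. Every class in $\pi_0\Gamma_B\cH^\%_B(M)\otimes\Q$ has a positive multiple of the form $\Theta(W,M)$, where $W$ is a topologically trivial family of smooth h-cobordisms on $M$ itself.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:realization} to $E=M\times I$ and take $W=E'$. Since $h$ is a diffeomorphism near the vertical boundary, $\Theta(W,M)=\Theta(h)$.
\end{proof}

\end{document}
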